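\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
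\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}
\title{The limiting spectral distribution of a Wigner tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bT_{d,N}$ be a real symmetric Wigner tensor of order $d\ge3$ whose diagonal entries have bounded densities. The characteristic polynomial of $\sqrt{d/N^{d-1}}\,\bT_{d,N}$ has $N(d-1)^{N-1}$ complex roots. We prove that their empirical distribution converges almost surely to a universal, rotation invariant law on the disc of radius $\Gamma(\frac{d}{d-1})^{(d-1)/2}$. The mass $q$ of a smaller concentric disc of radius $\rho$ is determined by
\[
 \int_0^\infty \exp\big(-\rho^2t^{d-1}-(1-q)t\big)\,dt=1 .
\]
The proof replaces Girko's Hermitization by a Monge--Amp\`ere energy. The Stein kernel of the associated measure is a resolvent of a contraction of the tensor, and we control these resolvents simultaneously for all complex contracting vectors.
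\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The first theorem about a random matrix ensemble is usually a limit law for the roots of its characteristic polynomial. This is the semicircle law for symmetric matrices \cite{Wig55} and the circular law for matrices with independent entries \cite{Gir84,Bai97,TV10}.

Symmetric tensors also have a characteristic polynomial, introduced by Qi \cite{Qi05}. Its roots form the spectrum studied in much of tensor analysis \cite{QL17} and spectral hypergraph theory \cite{CD12}. This paper finds their limiting distribution for a symmetric tensor with independent entries. Throughout, $d$ is the order of the tensor and
\[
 k:=d-1,\qquad D:=Nk^{N-1}.
\]

\begin{definition}[Contraction]
A tensor $\bA\in\R^{N^d}$ is \emph{symmetric} if its entries are unchanged by permutations of the $d$ indices. For $z\in\C^N$ and $p\le d$, set
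\[
 \bA[z^{\otimes p}](i_1,\dots,i_{d-p})=\sum_{j_1,\dots,j_p}\bA(i_1,\dots,i_{d-p},j_1,\dots,j_p)\,z_{j_1}\cdots z_{j_p}.
\]
Thus $\bA[z^{\otimes k}]$ is a vector and $\bA[z^{\otimes k-1}]$ is a complex symmetric matrix. We also write $z^{\circ p}=(z_1^p,\dots,z_N^p)$.
\end{definition}

\begin{definition}[Spectrum {\cite{Qi05,Lim05}}]\label{def:spectrum}
A number $\lambda\in\C$ is an \emph{eigenvalue} of $\bA$ if $\bA[z^{\otimes k}]=\lambda z^{\circ k}$ for some $z\ne0$. The \emph{characteristic polynomial} is the resultant
\[
 \chi_{\bA}(\lambda)=\Res\big(\lambda z^{\circ k}-\bA[z^{\otimes k}]\big).
\]
It is monic of degree $D$, and its roots $\lambda_1,\dots,\lambda_D$ are the eigenvalues. The \emph{empirical spectral distribution} is $\mu_{\bA}=\frac1D\sum_j\delta_{\lambda_j}$.
\end{definition}

For $d=2$ these are the usual notions. For every $d$, the eigenvalue equation is a statement about a contraction:
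\begin{equation}\label{eq:kernel}
 \big(\lambda\diag(z^{\circ k-1})-\bA[z^{\otimes k-1}]\big)z=0 .
\end{equation}
De Morais Goulart, Couillet and Comon \cite{dCC22} proposed to study random tensors through their contractions. They proved a semicircle law for contractions of the Gaussian orthogonal tensor ensemble (GOTE) of order three. Au and Garza-Vargas \cite{AGV23} extended it to all orders, to general entry distributions, and to families of contractions. These theorems describe matrices built from the tensor, and they leave three questions about the tensor itself.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{q1} Does its empirical spectral distribution have a limit, and what is the limit?
\item\label{q2} Does the limit depend on the distribution of the entries?
\item\label{q3} Can the limit be recovered from the contractions?
\end{enumerate}

The standard methods do not apply. For $d\ge3$ the eigenvalues are complex, so their power sums do not determine a limit. There are exponentially many of them. Moreover, the contracting vector in \eqref{eq:kernel} is complex and depends on the tensor, whereas \cite{dCC22,AGV23} treat fixed real vectors. We work with the ensemble of \cite{AGV23}.

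\begin{definition}[Wigner tensor]\label{def:wigner}
A sequence of random symmetric tensors $\bT_{d,N}\in\R^{N^d}$ is a \emph{Wigner tensor} if the entries are independent up to symmetry and:
\begin{enumerate}[label=(\roman*)]
\item every entry other than the diagonal entries $\bT_{d,N}(i,\dots,i)$ has mean zero;
\item an entry with at least three distinct indices has variance $1/n$, where $n$ is the number of distinct orderings of its indices;
\item for each $p$, the $p$-th absolute moments are bounded uniformly over the entries and over $N$.
\end{enumerate}
The tensor has a \emph{regular diagonal} if, for large $N$, each diagonal entry has a density bounded by $\exp(N^{1/30})$.
\end{definition}

\begin{remark}
Regularity concerns only $N$ entries, and the others may be discrete. It holds for the GOTE, and whenever the diagonal entries have uniformly bounded densities.
\end{remark}

We now define the limit. For $\kappa\in[0,1]$, let $b(\kappa)\ge0$ be the unique solution of
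\begin{equation}\label{eq:b}
 \int_0^\infty\exp\big(-\kappa t-b(\kappa)\,t^k\big)\,dt=1 .
\end{equation}
The function $b$ is continuous and strictly decreasing, with $b(1)=0$ and $b(0)=\rho_d^2$, where
\[
 \rho_d=\Gamma(1+1/k)^{k/2}.
\]
Let $\mu_d$ be the rotation invariant probability measure on $\C$ with
\[
 \mu_d(\{|w|\le\rho\})=1-b^{-1}(\rho^2),\qquad 0\le\rho\le\rho_d .
\]
Our main result answers \ref{q1} and \ref{q2}.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $\bT_{d,N}$ be a Wigner tensor with a regular diagonal. Put $\bA_N=\sqrt{d/N^{d-1}}\,\bT_{d,N}$. Then $\mu_{\bA_N}$ converges weakly to $\mu_d$ almost surely.
\end{theorem}

The proof answers \ref{q3}. Apart from an estimate at very small scales, its only probabilistic input is the next theorem. For a unit vector $u\in\C^N$, let
\[
 W(u)=\sqrt{\frac{d(d-1)}{N}}\;\bT_{d,N}[u^{\otimes d-2}].
\]
For a fixed real $u$ this matrix is asymptotically a standard semicircular element \cite{AGV23}. When $u^\tp u=\sum_iu_i^2$ is small, its resolvent behaves instead like that of a circular element, uniformly in $u$.

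\begin{theorem}\label{thm:uniform}
Let $d\ge3$ and let $\bT_{d,N}$ be a Wigner tensor. With probability at least $1-CN^{-2}$, the following holds for all unit vectors $u\in\C^N$, all $\sigma\in[N^{-1},1]$, and all complex matrices $\Lambda=\diag(\Lambda_1,\dots,\Lambda_N)$ with $\|\Lambda\|\le N^d$. We have $\|W(u)\|_2^2\le CN$, and the matrices $Y=\Lambda-W(u)$ and $R=(Y^*Y+\sigma^2)^{-1}$ satisfy
\begin{multline}\label{eq:uniform}
 \frac1N\sum_i\Big|\sigma R_{ii}-\frac{v}{v^2+|\Lambda_i|^2}\Big|
 +\frac1N\sum_i\Big|(YR)_{ii}-\frac{\Lambda_i}{v^2+|\Lambda_i|^2}\Big|\\
 +\Big|v-\sigma-\frac\sigma N\Tr R\Big|
 \le C\sigma^{-4}\big(N^{-1/4}+|u^\tp u|\big).
\end{multline}
Here $v\in[\sigma,\sigma+\sigma^{-1}]$ is a deterministic continuous function of $(\sigma,\Lambda)$.
\end{theorem}

\begin{example}[Order three]
For $d=3$ the support has radius $\sqrt\pi/2$. The mass $q$ of the disc of radius $\rho$ is given parametrically by
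\[
 \rho=e^{x^2}\int_x^\infty e^{-y^2}\,dy,\qquad q=1-2x\rho,\qquad x\ge0 .
\]
The density equals $2/\pi$ at the origin and $1/\pi$ at the edge. For general $d$, the density at the origin is $(d-1)!/\pi$.
\end{example}

\begin{example}[Order two]
For $d=2$, equation \eqref{eq:b} gives $b(\kappa)=1-\kappa$, so $\mu_2$ is the circular law. Theorem \ref{thm:main} is false in this case, since the limit is the semicircle law. The reason is that the bulk entries of $W(u)$ have second moment $(u^\tp u)^{d-2}/N$, taken without complex conjugation. The relevant vectors $u$ turn out to satisfy $u^\tp u\approx0$. Hence this moment is negligible exactly when $d\ge3$.
\end{example}

The proof of Theorem \ref{thm:main} starts by writing $D^{-1}\log|\chi_{\bA}(\lambda)|^2$ as a Monge--Amp\`ere energy, which can be regularized in the same way as a log-determinant. Derivatives of the energy are averages under an explicit probability measure on $\C^N$. The Stein kernel of this measure is, up to scaling and a rank one term, the resolvent $R$ of Theorem \ref{thm:uniform}. Integration by parts shows that $u^\tp u$ is small. Combined with \eqref{eq:uniform}, it also gives an ordinary differential equation for the distribution of the coordinates of $u$, whose solution produces \eqref{eq:b}. Section \ref{sec:background} sets up this framework, Section \ref{sec:main} proves Theorem \ref{thm:main}, and Section \ref{sec:technical} proves the two probabilistic estimates that it uses.

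\subsubsection*{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms of a matrix. The symbols $\partial_i$ and $\db_i$ denote $\partial/\partial z_i$ and $\partial/\partial\bar z_i$, and $\db\phi$ is the vector $(\db_i\phi)_i$. Unless stated otherwise, constants $C,c>0$ depend only on $d$ and the moment bounds.

\subsection{Extensions and limitations}

\subsubsection{Discrete entries}
Let $\bT_{d,N}$ be any Wigner tensor, for instance one with scaled Rademacher entries. Add to its diagonal entries independent uniform variables on $[-\varepsilon_N,\varepsilon_N]$, where $\varepsilon_N=\exp(-N^{1/30})$. The result has a regular diagonal, so Theorem \ref{thm:main} applies to it. We do not know how to remove this perturbation. Regularity is used only in Lemma \ref{lem:wegner}, which plays the role of the least singular value bound in the circular law.

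\subsubsection{Other spectral quantities}
Theorem \ref{thm:main} describes all but a vanishing fraction of the eigenvalues, and it makes no claim about the spectral radius. It also does not concern Z-eigenvalues, which are defined by $\bA[u^{\otimes k}]=\lambda u$ with $u$ a real unit vector.

\subsection{Comparison with existing results}
To our knowledge, the limit of $\mu_{\bA_N}$ had not been identified for any $d\ge3$, even for the GOTE. Cooper \cite{Coo20} studied the characteristic spectrum of random hypergraphs and bounded the spectral radius of symmetric Bernoulli tensors. Contractions by fixed vectors are treated in \cite{dCC22,AGV23,MT25}. Gurau \cite{Gur20} proposed a tensor analogue of the semicircle law, and Bonnin \cite{Bon24} proved its universality. That law is defined through polynomial invariants and is not a counting measure of eigenvalues.

Real Z-eigenvalues of Gaussian tensors are counted in \cite{ABC13,Bre19}, with recent non-Gaussian results in \cite{CLS26,KM26}. Complex eigenvalues of Gaussian tensors are studied in \cite{BB16,KK21,MS24}, using rotation invariant versions of the eigenvalue equation. Definition \ref{def:spectrum} has no such invariance.

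Several ingredients of our proof are known in other settings. The overall scheme follows Girko \cite{Gir84} and Bai \cite{Bai97}. The Monge--Amp\`ere energy is standard in complex geometry \cite{BBo10}, and formulas relating it to the resultant appear in holomorphic dynamics \cite{DeM03,BBe07}. Lemma \ref{lem:stein}(i) is a complex counterpart of Fathi's construction of Stein kernels from moment maps \cite{Fat19}. Averaging over diagonal entries goes back to Wegner \cite{Weg81}. We prove the versions of these facts that we need.

\section{Background}\label{sec:background}

\subsection{Resultants}
A \emph{system} is an $N$-tuple $f=(f_1,\dots,f_N)$ of homogeneous polynomials of degree $k$ on $\C^N$. We use the following classical facts \cite[Chapter 3]{CLO05}.

The resultant $\Res f$ is a polynomial in the coefficients of $f$. It is homogeneous of degree $k^{N-1}$ in each $f_i$, it satisfies $\Res(z^{\circ k})=1$, and it vanishes exactly when $f$ has a nonzero zero. If $\Res f\neq0$, then $f:\C^N\to\C^N$ is a proper map of degree $k^N$.

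Fix $i$. For generic $(f_j)_{j\ne i}$, the common zeros of these polynomials are $k^{N-1}$ simple points of projective space. If $Z_i\subset\C^N$ is a set of representatives, the Poisson formula states that
\begin{equation}\label{eq:poisson}
 \Res f=c\prod_{x\in Z_i}f_i(x),
\end{equation}
where $c\neq0$ does not depend on $f_i$.

\subsection{Monge--Amp\`ere measures}
Let $\mathcal V$ be the space of real-valued polynomials on $\C^N$ that are homogeneous of degree $k$ in $z$ and of degree $k$ in $\bar z$. For $\Phi\in\mathcal V$, let $H=H_\Phi$ be the complex Hessian, $H_{ij}=\db_i\partial_j\Phi$. Euler's identity gives
\begin{equation}\label{eq:euler}
 Hz=k\,\db\Phi,\qquad z^*Hz=k^2\Phi .
\end{equation}
Let $\cP$ be the convex cone of $\Phi\in\mathcal V$ with $\Phi>0$ and $H\succeq0$ away from the origin. Let $\cP^+$ be the open subcone on which $H\succ0$ away from the origin. For $\Phi\in\cP$, define
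\[
 d\nu_\Phi=(\pi k)^{-N}e^{-\Phi}\det H\,dz ,
\]
where $dz$ is Lebesgue measure. We write $\av{\cdot}_\Phi$, or simply $\av{\cdot}$, for integration against $\nu_\Phi$.

\begin{lemma}\label{lem:stein}
\begin{enumerate}[label=(\roman*)]
\item If $\Phi\in\cP^+$, and $\phi\in C^1(\C^N)$ and its gradient grow at most polynomially, then
\[
 \av{z_i\phi}=k\av{(H^{-1}\db\phi)_i}.
\]
\item If $\Phi\in\cP^+$, $V\in\mathcal V$, and $\psi$ is a polynomial in $(z,\bar z)$, then
\[
 \frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\av{\psi}_{\Phi+\varepsilon V}=-\Big\langle\sum_{i,j}\partial_iV\,(H^{-1})_{ij}\,\db_j\psi\Big\rangle_\Phi .
\]
\item For $\Phi\in\cP$, the measure $\nu_\Phi$ is a probability measure. Under it, $\Phi(z)$ has the $\mathrm{Gamma}(N,1)$ distribution and is independent of $u=z/|z|$. The density of $u$ on the unit sphere is $c_N\det H(u)/\Phi(u)^N$, where $c_N$ does not depend on $\Phi$.
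\end{enumerate}
\end{lemma}

\begin{proof}
(i) The matrix $H$ is the Jacobian of $(\partial_j\Phi)_j$ with respect to $\bar z$. Piola's identity therefore gives $\sum_j\db_j(\adj H)_{ij}=0$. By \eqref{eq:euler},
\[
 z_i\,e^{-\Phi}\det H=-k\sum_j(\adj H)_{ij}\,\db_je^{-\Phi}.
\]
Multiply by $\phi$ and integrate by parts.

(ii) The derivative equals $\av{\psi\,(\Tr(H^{-1}H_V)-V)}$. Apply (i) to $\phi=\psi\,\partial_iV$, sum over $i$, and use $\sum_iz_i\partial_iV=kV$.

(iii) By (ii) with $\psi=1$, the total mass is constant on $\cP^+$, and by continuity it is constant on $\cP$. For $\Phi=|f|^2$ with $\Res f\ne0$, we have $\det H=|\det(\partial_jf_i)|^2$. The substitution $y=f(z)$ shows that the mass is one. The remaining claims follow by using $(\Phi(z),u)$ as polar coordinates, because $\det H$ is homogeneous of degree $2N(k-1)$.
\end{proof}

\begin{proposition}[Energy]\label{prop:energy}
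There is a continuous function $\cE:\cP\to\R$, smooth on $\cP^+$, such that along every $C^1$ path in $\cP$,
\begin{equation}\label{eq:energy}
 \frac{d}{dt}\cE(\Phi_t)=\frac1N\big\langle\dot\Phi_t\big\rangle_{\Phi_t},
\end{equation}
and such that $\cE(|f|^2)=D^{-1}\log|\Res f|^2$ whenever $\Res f\ne0$. The function $\cE$ is nondecreasing, and $\cE(t\Phi)=\cE(\Phi)+\log t$ for $t>0$.
\end{proposition}

\begin{proof}
For $U,V\in\mathcal V$, Lemma \ref{lem:stein}(ii) shows that the derivative of $\av{U}$ in the direction $V$ is $-\av{(\db V)^*H^{-1}\db U}$. This number is real, and it is conjugated when $U$ and $V$ are exchanged. It is therefore symmetric in $U$ and $V$. So the one-form $V\mapsto N^{-1}\av V_\Phi$ is closed on the convex set $\cP^+$.

The one-form is continuous on $\cP$. Define $\cE(\Phi)$ by integrating it along the segment from $|z|^{2k}$ to $\Phi$. Then \eqref{eq:energy} holds in $\cP^+$. It extends to $\cP$ by adding $\varepsilon|z|^{2k}$ to the path and letting $\varepsilon\downarrow0$. Monotonicity follows by integrating along segments, and the scaling rule follows from $\av\Phi_\Phi=N$.

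It remains to compare $\cE(|f|^2)$ with the resultant. The set $\{\Res\ne0\}$ is connected and we may add a constant to $\cE$. So it suffices to compare derivatives at a generic $f$, when a single $f_i$ is moved in the direction of a polynomial $g$. By \eqref{eq:energy} and the substitution $y=f(z)$, the derivative of $\cE(|f|^2)$ is
\[
 \frac2N\real\av{g\bar f_i}=\frac{2}{Nk^N}\real\int\bar y_i\,\ell(y)\,\frac{e^{-|y|^2}}{\pi^N}\,dy,\qquad \ell(y)=\sum_{x:\,f(x)=y}g(x).
\]
The function $\ell$ is holomorphic off the branch locus and locally bounded, hence entire. It is homogeneous of degree one, hence linear. So the integral equals $\ell(e_i)$.

The fiber $f^{-1}(e_i)$ has $k$ points on each line through a point of $Z_i$. Thus $\ell(e_i)=k\sum_{x\in Z_i}g(x)/f_i(x)$. By \eqref{eq:poisson}, this is $k$ times the derivative of $\log\Res f$. Since $Nk^N=kD$, the two derivatives agree.
\end{proof}

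\subsection{Hermitization}
For a symmetric tensor $\bA$, a number $\lambda\in\C$, and $s\ge0$, put
\[
 f(z)=\lambda z^{\circ k}-\bA[z^{\otimes k}],\qquad r=\frac{|z|^2}{N},\qquad \Phi_{\lambda,s}=|f|^2+sNr^k .
\]
Then $\Phi_{\lambda,s}\in\cP^+$ for $s>0$, and $\Phi_{\lambda,0}\in\cP$ unless $\lambda$ is an eigenvalue. Define
\[
 L(\lambda,s)=\cE(\Phi_{\lambda,s}),\qquad m(\lambda,s)=\partial_sL(\lambda,s)=\av{r^k}.
\]
Proposition \ref{prop:energy} gives, for $\lambda$ outside the spectrum,
\begin{equation}\label{eq:hermitization}
 \int\log|\lambda-w|^2\,d\mu_{\bA}(w)=L(\lambda,s)-\int_0^sm(\lambda,t)\,dt .
\end{equation}

The case $d=2$ is a useful guide. There $\nu_\Phi$ is the complex Gaussian measure with covariance $((\lambda-\bA)^*(\lambda-\bA)+s)^{-1}$, and $m$ is the normalized trace of this matrix. Formula \eqref{eq:hermitization} is then Girko's Hermitization. The usual convergence criterion carries over to every order.

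\begin{proposition}\label{prop:criterion}
Let $(\bA_N)$ be deterministic symmetric tensors, with associated functions $L_N$ and $m_N$. Let $\mu$ be a rotation invariant probability measure with compact support. Suppose that:
\begin{enumerate}[label=(P\arabic*)]
\item\label{p1} for each $s\in(0,1]$, the functions $\bar\lambda\,\partial_{\bar\lambda}L_N(\lambda,s)$ are uniformly bounded and converge pointwise to a function $q_s(\lambda)\in[0,1]$, and $q_s(\lambda)\to\mu(\{|w|\le|\lambda|\})$ as $s\downarrow0$;
\item\label{p2} for each $K>0$,
\[
 \lim_{s\downarrow0}\limsup_{N\to\infty}\int_{|\lambda|\le K}\int_0^sm_N(\lambda,t)\,dt\,d\lambda=0 .
\]
\end{enumerate}
Then $\mu_{\bA_N}\to\mu$ weakly.
\end{proposition}

\begin{proof}
Let $\varphi\in C_c^\infty(\C)$. Since $\partial_\lambda\partial_{\bar\lambda}\log|\lambda|^2=\pi\delta_0$, formula \eqref{eq:hermitization} gives
\[
 \int\varphi\,d\mu_{\bA_N}=-\frac1\pi\int\partial_\lambda\varphi\;\partial_{\bar\lambda}L_N(\lambda,s)\,d\lambda-\frac1\pi\int\partial_\lambda\partial_{\bar\lambda}\varphi\int_0^sm_N(\lambda,t)\,dt\,d\lambda .
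\]
Let $N\to\infty$ and then $s\downarrow0$. The second term vanishes by \ref{p2}. As $1/|\lambda|$ is locally integrable, \ref{p1} shows that the first term tends to
\[
 -\frac1\pi\int\partial_\lambda\varphi\;\frac{\mu(\{|w|\le|\lambda|\})}{\bar\lambda}\,d\lambda .
\]
By rotation invariance, the fraction equals $\int(\bar\lambda-\bar w)^{-1}d\mu(w)$ almost everywhere. So the limit is $\int\varphi\,d\mu$. Vague convergence to a probability measure is weak convergence.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Setup for \texorpdfstring{$d\ge3$}{d at least 3}}
From now on $\bA=\bA_N$, $k\ge2$, and $s=\sigma^2\in(0,1]$. For $z\neq0$, set
\[
 u=\frac{z}{|z|},\qquad \tau_i=N|u_i|^2,\qquad \Lambda_i=\sqrt k\,\lambda\,(\sqrt Nu_i)^{k-1},\qquad Y=\Lambda-W(u).
\]
The Jacobian $J=(\partial_jf_i)$ equals $\sqrt{kr^{k-1}}\,Y$. The Hessian of $\Phi_{\lambda,s}$ is therefore
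\[
 H=kr^{k-1}\Theta^{-1},\qquad\text{where}\qquad \Theta:=\big(Y^*Y+s(I+(k-1)uu^*)\big)^{-1}.
\]
With $R=(Y^*Y+s)^{-1}$, we have $0\prec\Theta\preceq R\preceq s^{-1}$, and $R-\Theta$ has rank one. Also $0\preceq Y\Theta Y^*\preceq I$, and $\|Y\Theta\|,\|YR\|\le\sigma^{-1}$. Lemma \ref{lem:stein}(i) becomes
\begin{equation}\label{eq:stein}
 \av{z_i\phi}=\av{r^{1-k}(\Theta\,\db\phi)_i}.
\end{equation}

In contrast with the matrix case, the measure $\nu_\Phi$ is not Gaussian, and its Stein kernel depends on $z$. The next lemma collects what we need to know about it. It holds for every symmetric tensor.

\begin{lemma}\label{lem:identities}
\begin{enumerate}[label=(\roman*)]
\item The function $s\mapsto s\,m(\lambda,s)$ is nondecreasing.
\item We have $\bar\lambda\,\partial_{\bar\lambda}L=\frac1N\sum_i\av{(Y\Theta)_{ii}\bar\Lambda_i}$.
\item We have $\av{r^k|u^\tp u|^2}\le k/(sN)$.
\item Let $g\in C^1([0,\infty))$ and $\psi\in C^1(\C^N\setminus\{0\})$ satisfy $|g(t)|+|tg'(t)|\le K$ and $|\psi|+|z||\nabla\psi|\le K$. Put $h(t)=tg(t)$. Then
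\[
 \Big|\Big\langle\psi\cdot\frac1N\sum_i\big(r^kh(\tau_i)-\Theta_{ii}h'(\tau_i)\big)\Big\rangle\Big|\le\frac{CK^2}{sN}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:stein}(ii) with $\psi=r^k$ and $V=Nr^k$ gives $\partial_sm=-k\av{r^k\,u^*\Theta u}$. Since $\Theta\preceq s^{-1}(I+(k-1)uu^*)^{-1}$, we have $u^*\Theta u\le1/(sk)$. Hence $\partial_sm\ge-m/s$.

(ii) By \eqref{eq:energy}, $\partial_{\bar\lambda}L=\frac1N\sum_i\av{f_i\bar z_i^k}$. Write $f_i=k^{-1}\sum_jJ_{ij}z_j$, and note that $J$ is holomorphic. Lemma \ref{lem:stein}(i) gives $\av{f_i\bar z_i^k}=\av{(JH^{-1})_{ii}\,k\bar z_i^{k-1}}$. Now use $k\lambda z_i^{k-1}=\sqrt{kr^{k-1}}\,\Lambda_i$.

(iii) Apply \eqref{eq:stein} to $\phi=N^{-2}z_i\,\overline{z^\tp z}\,r^{k-2}$ and sum over $i$. The left side becomes $\av{r^k|u^\tp u|^2}$. Since $|\db(\overline{z^\tp z}\,r^{k-2})|\le k|z|r^{k-2}$, the right side is at most $k/(sN)$ in modulus.

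(iv) Apply \eqref{eq:stein} to $\phi=\bar z_i\,g(\tau_i)\,r^{k-1}\psi$, which extends to a $C^1$ function on $\C^N$. We have $z_i\phi=r^kh(\tau_i)\psi$ and
\[
 r^{1-k}\db\phi=h'(\tau_i)\psi\,e_i+\bar z_i\big((k-1)g(\tau_i)-\tau_ig'(\tau_i)\big)\psi\,\frac{z}{|z|^2}+\bar z_i\,g(\tau_i)\,\db\psi .
\]
After summation over $i$, the last two terms contribute at most $CK^2\|\Theta\|$, by the Cauchy--Schwarz inequality.
\end{proof}

Call a realization of $\bT_{d,N}$ \emph{good} if it satisfies the conclusions of Theorem \ref{thm:uniform}. That theorem is proved in Section \ref{sec:uniform}. For $|\lambda|\le N$ and large $N$ we have $\|\Lambda\|\le N^d$. So for a good tensor, \eqref{eq:uniform} applies at every $z\neq0$.

\subsection{Convergence at fixed regularization}
This subsection is deterministic. Probabilities and limits in law refer to the measures $\nu_{\Phi_{\lambda,s}}$.

\begin{proposition}\label{prop:fixed}
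Fix $\lambda\in\C$ and $s=\sigma^2\in(0,1]$, and put $a=|\lambda|^2$. Let $v_*>\sigma$ be the unique solution of
\begin{equation}\label{eq:vstar}
 \int_0^\infty\exp\Big(-v(v-\sigma)\,t-a\Big(1-\frac\sigma v\Big)t^k\Big)\,dt=1 .
\end{equation}
Along any sequence of good tensors, $|\bar\lambda\,\partial_{\bar\lambda}L_N|\le1+C/\sigma$ and
\[
 \bar\lambda\,\partial_{\bar\lambda}L_N(\lambda,s)\longrightarrow1-v_*(v_*-\sigma).
\]
\end{proposition}

The solution exists and is unique because the integral in \eqref{eq:vstar} decreases strictly from $\infty$ to $0$ on $(\sigma,\infty)$.

\begin{proof}
We first show that $r$ is tight in $(0,\infty)$. We then identify the empirical distribution of the $\tau_i$, and finally evaluate the formula in Lemma \ref{lem:identities}(ii).

\subsubsection*{Step 1: Tightness and isotropy}
Since $r^k\le\Phi/(sN)$, Lemma \ref{lem:stein}(iii) shows that $r^k$ is bounded in $L^2$.

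The $\tau_i$ have average one and $\|W(u)\|_2^2\le CN$. So at least $N/4$ indices satisfy both $\tau_i\le2$ and $|W(u)e_i|^2\le4C$. For these indices,
\[
 \Theta_{ii}\ge\frac1{(\Theta^{-1})_{ii}}\ge\frac{1}{|Ye_i|^2+k}\ge4c_0,
\]
where $c_0>0$ depends on $\lambda$ but not on $N$ or $z$. Thus $N^{-1}\Tr\Theta\ge c_0$ everywhere.

Apply Lemma \ref{lem:identities}(iv) with $g=1$. For $\psi$ take a smooth function of $\log r$, with values in $[0,1]$, that equals $1$ for $r\le\varepsilon$ and $0$ for $r\ge2\varepsilon$. This gives
\[
 c_0\,\nu_\Phi(r\le\varepsilon)\le(2\varepsilon)^k+\frac{C}{sN}.
\]
Hence $\log r$ is tight. By Lemma \ref{lem:identities}(iii), $u^\tp u\to0$ in probability. So the right side of \eqref{eq:uniform} is bounded and tends to zero in probability.

\subsubsection*{Step 2: The distribution of the coordinates}
The measure $\eta_N=\frac1N\sum_i\delta_{\tau_i}$ lies in the weakly compact set of probability measures on $[0,\infty)$ with mean at most one. Let $(\eta,r,v)$ be a subsequential limit in law of $(\eta_N,r,v)$, where $v$ is the number in Theorem \ref{thm:uniform}. Put
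\[
 p(t)=v^2+ka\,t^{k-1},\qquad \theta=1-\sigma/v ,
\]
and note that $v^2+|\Lambda_i|^2=p(\tau_i)$. The first and third terms in \eqref{eq:uniform} give
\begin{equation}\label{eq:dyson}
 \theta=\int\frac{d\eta}{p}>0\qquad\text{almost surely}.
\end{equation}
For fixed $\eta$, the left side increases in $v$ and the right side decreases. So $v$ is a measurable function of $\eta$.

Now use Lemma \ref{lem:identities}(iv) with
\[
 \psi=\Psi\Big(\log r,\int g_1\,d\eta_N,\dots,\int g_n\,d\eta_N\Big),
\]
where $\Psi\in C_c^\infty(\R^{n+1})$ and $g_j\in C_c^\infty([0,\infty))$. The bound on $|z||\nabla\psi|$ holds uniformly in $N$, because
\[
 \db_l\int g_j\,d\eta_N=\frac{z_l}{|z|^2}\Big(g_j'(\tau_l)-\int tg_j'(t)\,d\eta_N\Big).
\]
Since $R-\Theta$ has rank one, we have $\sum_i|R_{ii}-\Theta_{ii}|\le1/s$. By \eqref{eq:uniform} we may therefore replace $\Theta_{ii}$ by $v/(\sigma p(\tau_i))$ and pass to the limit. For $h\in C_c^\infty([0,\infty))$ with $h(0)=0$, we find that
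\[
 r^k\int h\,d\eta-\frac v\sigma\int\frac{h'}{p}\,d\eta
\]
is orthogonal to every test function of the above form. It is a function of $(r,\eta)$, so it vanishes almost surely.

The same argument applies to $g=1$, for which $\frac1N\sum_ih(\tau_i)=1$ exactly. With \eqref{eq:dyson}, it gives $r^k=v\theta/\sigma$. Using a countable dense family of functions $h$, we conclude that almost surely
\begin{equation}\label{eq:ode}
 \theta\int h\,d\eta=\int\frac{h'}{p}\,d\eta\qquad\text{for all }h\in C_c^\infty([0,\infty))\text{ with }h(0)=0 .
\end{equation}

Let $\tilde\eta=\eta/p$. On $(0,\infty)$, equation \eqref{eq:ode} says that $\tilde\eta'=-\theta p\,\tilde\eta$ in the sense of distributions. So $\tilde\eta$ has density $c_1\exp(-\theta(v^2t+at^k))$ there, for some $c_1\ge0$. Taking $h$ with $h'(0)=1$ in \eqref{eq:ode} then shows that $\tilde\eta(\{0\})=0$. Since $\eta=p\tilde\eta$ has mass one, $c_1=\theta$. Now \eqref{eq:dyson} reads
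\[
 \int_0^\infty\exp\big(-\theta v^2t-\theta at^k\big)\,dt=1,
\]
which is \eqref{eq:vstar}. Thus $v=v_*$, and $\eta$ is a deterministic measure with a density. The limit does not depend on the subsequence, so $(\eta_N,v)\to(\eta,v_*)$ in probability.

\subsubsection*{Step 3: The derivative of the energy}
Since $\Lambda^*=Y^*+W(u)^*$,
\[
 |(Y\Theta)_{ii}\bar\Lambda_i|\le1+\sigma^{-1}|W(u)^*e_i| .
\]
By the Cauchy--Schwarz inequality, every set $S$ of at most $N/M$ indices satisfies
\begin{equation}\label{eq:tail}
 \frac1N\sum_{i\in S}|(Y\Theta)_{ii}\bar\Lambda_i|\le\frac1M+\frac{C}{\sigma\sqrt M}.
\end{equation}
With $M=1$, this and Lemma \ref{lem:identities}(ii) give the asserted bound.

For large $M$, apply \eqref{eq:tail} to $S=\{i:\tau_i>M\}$. On the other indices $\Lambda_i$ is bounded. The matrix $YR-Y\Theta$ has rank at most one and norm at most $2/\sigma$, so we may use the second term of \eqref{eq:uniform} on those indices. Letting $N\to\infty$ and then $M\to\infty$, we get
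\[
 \frac1N\sum_i(Y\Theta)_{ii}\bar\Lambda_i\longrightarrow\int\frac{ka\,t^{k-1}}{p(t)}\,d\eta=1-v_*^2\theta=1-v_*(v_*-\sigma)
\]
in probability. Bounded convergence finishes the proof.
\end{proof}

\subsection{Removing the regularization and almost sure convergence}
We bound $m$ separately at moderate and at very small scales.

\begin{lemma}\label{lem:moderate}
For large $N$, every good tensor satisfies $m(\lambda,s)\le Cs^{-1/2}$ for all $|\lambda|\le N$ and $N^{-1/10}\le s\le1$.
\end{lemma}

\begin{proof}
Let $\delta$ be the right side of \eqref{eq:uniform}. That inequality gives $\frac\sigma N\Tr R\le\min(v,1/v)+\delta\le1+\delta$.

Apply Lemma \ref{lem:identities}(iv) with $g=1$. For $\psi$ take a smooth function of $\log r$, with values in $[0,1]$, that equals $0$ for $r\le1$ and $1$ for $r\ge2$. Since $\Theta\preceq R$,
\[
 m\le2^k+\av{r^k\psi}\le2^k+\sigma^{-1}\av{(1+\delta)\mathbf 1_{r\ge1}}+\frac C{sN}.
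\]
Lemma \ref{lem:identities}(iii) gives $\av{|u^\tp u|\mathbf 1_{r\ge1}}\le(k/(sN))^{1/2}\le CN^{-1/4}$. Since $\sigma^{-4}\le N^{1/5}$, it follows that $\av{\delta\mathbf 1_{r\ge1}}\le C$.
\end{proof}

The next lemma is proved in Section \ref{sec:wegner}.

\begin{lemma}[Wegner estimate]\label{lem:wegner}
If the diagonal entries of $\bT_{d,N}$ have densities bounded by $K_N$, then for all $\lambda\in\C$ and $s\in(0,1]$,
\[
 \E\,m(\lambda,s)\le CN^{C}K_N^{1/2}s^{-3/4}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:uniform} and the Borel--Cantelli lemma, almost surely $\bT_{d,N}$ is good for all large $N$. We check the hypotheses of Proposition \ref{prop:criterion} with $\mu=\mu_d$.

For \ref{p1}, Proposition \ref{prop:fixed} gives the bound and the convergence, with $q_s=1-\kappa$ and $\kappa=v_*(v_*-\sigma)$. Put $\theta=1-\sigma/v_*\in(0,1)$. By \eqref{eq:b} and \eqref{eq:vstar}, we have $\kappa\in(0,1]$ and
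\[
 b(\kappa)=a\theta,\qquad \kappa(1-\theta)^2=s\theta .
\]
So any limit point $(\kappa_0,\theta_0)$ as $s\downarrow0$ satisfies $b(\kappa_0)=a\theta_0$ and $\kappa_0(1-\theta_0)=0$. If $a<b(0)$, this forces $\theta_0=1$ and $\kappa_0=b^{-1}(a)$. If $a\ge b(0)$, it forces $\kappa_0=0$. In both cases $q_s(\lambda)\to\mu_d(\{|w|\le|\lambda|\})$.

For \ref{p2}, put $s_N=\exp(-N^{1/25})$. Lemma \ref{lem:wegner} with $K_N=\exp(N^{1/30})$ gives
\[
 \sum_{N\ \mathrm{large}}\E\int_{|\lambda|\le K}\int_0^{s_N}m_N(\lambda,t)\,dt\,d\lambda<\infty .
\]
Hence, almost surely, the double integral tends to zero for every integer $K$.

For $t\le N^{-1/10}$, Lemmas \ref{lem:identities}(i) and \ref{lem:moderate} give $t\,m_N(\lambda,t)\le CN^{-1/20}$. Therefore, for $|\lambda|\le K$ and large $N$,
\[
 \int_{s_N}^{s}m_N(\lambda,t)\,dt\le CN^{-1/20}\log(1/s_N)+C\int_0^st^{-1/2}\,dt\le CN^{-1/100}+C\sqrt s .
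\]
This proves \ref{p2}, and the theorem follows.
\end{proof}

\section{Proofs of the technical results}\label{sec:technical}

\subsection{Proof of Theorem \ref{thm:uniform}}\label{sec:uniform}
The idea is that a normalized trace of the resolvent concentrates at a speed much larger than $N\log N$. This permits a union bound over all contracting vectors. Set
\[
 \cK(Y)=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix},\qquad
 \cG=(\sigma+\cK(Y))^{-1}=\begin{pmatrix}\sigma\tilde R&-YR\\RY^*&\sigma R\end{pmatrix},
\]
where $\tilde R=(YY^*+\sigma^2)^{-1}$. As $\cK(Y)$ is skew-Hermitian, $\|\cG\|\le1/\sigma$. Let $\cQ$ range over the $2\times2$ block matrices whose four blocks are diagonal, with entries of modulus at most one. Put
\[
 F=\frac1N\real\Tr(\cQ\cG),\qquad \cM=(v+\cK(\Lambda))^{-1}.
\]
We will define $v$ and show that, with the stated probability and for all values of the parameters,
\begin{gather}
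 \Big|F-\frac1N\real\Tr(\cQ\cM)\Big|\le C\sigma^{-4}\big(N^{-1/4}+|u^\tp u|\big),\label{eq:goal1}\\
 \Big|v-\sigma-\frac1N\sum_i\frac{v}{v^2+|\Lambda_i|^2}\Big|\le C\sigma^{-4}N^{-1}.\label{eq:goal2}
\end{gather}
Maximizing \eqref{eq:goal1} over $\cQ$ bounds the first two terms of \eqref{eq:uniform}. Then \eqref{eq:goal2} bounds the third.

\subsubsection*{Step 1: Coordinates}
For each multiset $I$ of $d$ indices, let $\mathbf E_I$ be the indicator of the orderings of $I$, normalized to have Euclidean norm one. Write $\bT_{d,N}=\sum_I\xi_I\mathbf E_I$. The $\xi_I$ are independent, and they have variance one when $I$ has at least three distinct elements. The GOTE is the case where all $\xi_I$ are standard Gaussian.

Let $B=N^{1/20}$. By the moment bounds, all $|\xi_I|\le B$ with probability at least $1-CN^{-2}$. So we may replace $\xi_I$ by $\xi_I\mathbf 1_{|\xi_I|\le B}$. This changes the first two moments by less than any fixed power of $1/N$.

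We have $W(u)=\sum_I\xi_IW_I$ with $W_I=\sqrt{dk/N}\,\mathbf E_I[u^{\otimes k-1}]$. Each $W_I$ has rank at most $d$. Put $w_I=\|W_I\|_2$. Contraction by a unit tensor does not increase the Euclidean norm. So the linear map $\xi\mapsto W(u)$, with the Hilbert--Schmidt norm on its range, has norm at most $CN^{-1/2}$. Its rank is at most $2N^2$. Consequently
\begin{equation}\label{eq:w}
 w_I\le CN^{-1/2},\qquad \sum_Iw_I^2\le CN,\qquad \sum_{I\text{ with at most two distinct elements}}w_I^2\le C .
\end{equation}
The last bound holds because $w_I^2\le C(|u_i|^2+|u_j|^2)/N$ when all elements of $I$ lie in $\{i,j\}$. Differentiating the resolvent gives, for every $\xi$,
\begin{equation}\label{eq:derivs}
 |\nabla_\xi F|\le\frac{C}{\sigma^2N},\qquad \Big|\frac{\partial^pF}{\partial\xi_I^p}\Big|\le\frac{Cw_I^p}{\sigma^{p+1}N}\quad(p=1,2,3).
\end{equation}

\subsubsection*{Step 2: Uniform concentration}
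We use the following inequality \cite[Theorem 6.7]{BLM13}. Let $Z$ be a function of independent variables, and let $Z_I$ be its infimum over the $I$-th variable. If $\sum_I(Z-Z_I)^2\le V$ everywhere, then $\pr(Z>\E Z+t)\le e^{-t^2/(2V)}$.

For $Z=\pm F$, Taylor's formula with \eqref{eq:w} and \eqref{eq:derivs} lets us take $V=CB^4\sigma^{-6}N^{-2}$. Hence
\[
 \pr\big(|F-\E F|>\sigma^{-3}N^{-1/4}\big)\le2\exp(-cN^{13/10}).
\]
The function $Z=\|W(u)\|_2$ is convex and $CN^{-1/2}$-Lipschitz in $\xi$, so for it we may take $V=CB^2/N$. By \eqref{eq:w}, its mean is at most $C\sqrt N$. So it exceeds $(C+1)\sqrt N$ with probability at most $\exp(-cN^{19/10})$.

The parameters $(u,\sigma,\Lambda,\cQ)$ range over a set of dimension $O(N)$ and diameter at most $N^C$. Since $|\xi_I|\le B$ and $\sigma\ge1/N$, the functions $F$, $\E F$ and $\|W(u)\|_2$ are $N^C$-Lipschitz in the parameters. Take a union bound over a net of size $\exp(CN\log N)$. With probability at least $1-CN^{-2}$, for all values of the parameters,
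\begin{equation}\label{eq:conc}
 |F-\E F|\le C\sigma^{-3}N^{-1/4},\qquad \|W(u)\|_2^2\le CN .
\end{equation}

\subsubsection*{Step 3: Reduction to a complex symmetric Gaussian matrix}
Replace the $\xi_I$ one at a time by standard Gaussians, and expand $F$ to third order. Up to the negligible effect of truncation, the means differ only for diagonal $I$, and the variances differ only when $I$ has at most two distinct elements. By \eqref{eq:w} and \eqref{eq:derivs}, $\E F$ changes by at most
\[
 \frac{C}{\sigma^4N}\Big(\sum_Iw_I^3+C+\sum_{I\text{ diagonal}}w_I\Big)\le C\sigma^{-4}N^{-1/2}.
\]

Now let $\bT_{d,N}$ be the GOTE. Let $P$ be the orthogonal projection onto the complement of $\real u$ and $\imag u$. For real vectors $x,y,x',y'$ in the range of $P$, put
\[
 \gamma=\frac1N\big((x\cdot x')(y\cdot y')+(x\cdot y')(y\cdot x')\big).
\]
The covariance of the GOTE is the inner product of symmetrized tensors. Since $d!/(k-1)!=dk$, this gives, with $W=W(u)$,
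\[
 \E\big[(x^\tp Wy)\overline{(x'^\tp Wy')}\big]=\gamma,\qquad \E\big[(x^\tp Wy)(x'^\tp Wy')\big]=(u^\tp u)^{k-1}\gamma .
\]
Write $(u^\tp u)^{k-1}=\omega e^{2\ii\alpha}$ with $\omega\in[0,1]$. Let $X_1,X_2$ be independent GOE matrices with off-diagonal variance $1/N$. Then $PWP$ has the law of
\[
 e^{\ii\alpha}P\Big(\sqrt{\tfrac{1+\omega}2}\,X_1+\ii\sqrt{\tfrac{1-\omega}2}\,X_2\Big)P .
\]
Let $S=e^{\ii\alpha}(X_1+\ii X_2)/\sqrt2$, whose law does not depend on $\alpha$. We can couple $W$ and $S$ so that $W-S$ is the sum of a matrix of rank at most $8$ and a matrix of expected norm at most $C\omega$.

Because $k\ge2$, we have $\omega\le|u^\tp u|$. By the resolvent identity, replacing $W$ by $S$ changes $\E F$ by at most $C\sigma^{-1}N^{-1}+C\sigma^{-2}|u^\tp u|$.

\subsubsection*{Step 4: The Dyson equation}
Take $Y=\Lambda-S$. Put $g=\frac\sigma N\Tr R=\frac\sigma N\Tr\tilde R$, and define
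\[
 v=\sigma+\E g\in[\sigma,\sigma+\sigma^{-1}].
\]
This is a continuous function of $(\sigma,\Lambda)$. For a fixed matrix $M$,
\[
 \E[SMS]=0,\qquad \E[SMS^*]=\E[S^*MS]=\frac{\Tr M}{N}\,I+\frac{M^\tp}{N}.
\]
Gaussian integration by parts therefore gives
\[
 \big\|\E[\cK(S)\cG]+\E[g\cG]\big\|\le\sigma^{-2}N^{-1}.
\]
The Gaussian Poincar\'e inequality gives $\operatorname{Var}g\le C\sigma^{-4}N^{-2}$. Taking expectations in the identity $(\sigma+\cK(\Lambda)-\cK(S))\cG=I$, we obtain
\[
 \big\|(v+\cK(\Lambda))\,\E\cG-I\big\|\le C\sigma^{-3}N^{-1},\qquad\text{so}\qquad \|\E\cG-\cM\|\le C\sigma^{-4}N^{-1}.
\]
The trace of the lower right block gives \eqref{eq:goal2}. Combining the last bound with Step 3 and \eqref{eq:conc} gives \eqref{eq:goal1}.\qed

\subsection{Proof of Lemma \ref{lem:wegner}}\label{sec:wegner}
The energy is subharmonic in each diagonal entry, with bounded Riesz mass. We show that its Laplacians control $m^2$. This is where the symmetry of the tensor is essential.

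Put $\beta(u)=\Phi/(Nr^k)$, which depends only on $u$, and set
\[
 h_i=\av{|u_i|^{2k+2}\beta(u)^{-2}}.
\]
Lemma \ref{lem:stein}(iii) gives $m=\av{\beta^{-1}}$. Since $\sum_i|u_i|^{2k+2}\ge N^{-k}$,
\begin{equation}\label{eq:mh}
 m^2\le N^k\sum_ih_i .
\end{equation}

Fix $i$ and condition on all entries other than the $i$-th diagonal entry. That entry appears in $f$ only through the coefficient $\zeta=\lambda-\bA_N(i,\dots,i)$ of $z_i^k$ in $f_i$. Regard $\zeta$ as a free complex variable, so that $L$ and $h_i$ become functions of $\zeta$. The matrix $Y=J/\sqrt{kr^{k-1}}$ remains symmetric.

\subsubsection*{Step 1: A lower bound on the Laplacian}
By \eqref{eq:energy}, $N\partial_\zeta L=\av{z_i^k\bar f_i}$. Lemma \ref{lem:stein}(ii) is linear in $V$, so it applies to $V=\partial_{\bar\zeta}\Phi=f_i\bar z_i^k$. It gives
\[
 N\partial_{\bar\zeta}\partial_\zeta L=\av{|z_i|^{2k}\big(1-(JH^{-1}J^*)_{ii}\big)}=\av{|z_i|^{2k}\big(1-(Y\Theta Y^*)_{ii}\big)}.
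\]
Now $I-Y\Theta Y^*\succeq I-YRY^*=s\tilde R$. As $Y$ is symmetric, $\tilde R$ is the complex conjugate of $R$. Thus $\tilde R_{ii}=R_{ii}\ge\Theta_{ii}$. By the Cauchy--Schwarz inequality and \eqref{eq:euler},
\[
 \Theta_{ii}\ge\frac{|u_i|^2}{u^*\Theta^{-1}u}=\frac{|u_i|^2}{k\beta(u)}.\]
Also $|z_i|^{2k}=N^{k-1}|u_i|^{2k}\Phi/\beta(u)$, and $\Phi$ is independent of $u$ with mean $N$. Altogether,
\begin{equation}\label{eq:laplacian}
 \partial_{\bar\zeta}\partial_\zeta L\ge\frac{sN^{k-1}}{k}\,h_i(\zeta).
\end{equation}

In particular, $L$ is subharmonic in $\zeta$. Since $s>0$, we have $\Phi\le C'(1+|\zeta|^2)\,\Phi|_{\zeta=0}$ for some $C'$ not depending on $\zeta$. Proposition \ref{prop:energy} then gives $L\le\log(1+|\zeta|^2)+C''$. By Jensen's formula, $\int_\C\partial_{\bar\zeta}\partial_\zeta L\,d\zeta\le\pi$. With \eqref{eq:laplacian}, this yields
\begin{equation}\label{eq:plane}
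 \int_\C h_i(\zeta)\,d\zeta\le\frac{C}{s}.
\end{equation}

\subsubsection*{Step 2: From the plane to a line}
Change $\zeta$ by at most $\varepsilon=\sigma N^{-d}$. Then $|f(z)|$ changes by at most $\varepsilon|z|^k\le N^{-1}\sqrt{\Phi(z)}$. The matrix $Y$ changes by at most $C\sigma/N$ in norm, while $\Theta^{-1}\succeq\sigma^2$.

So $\Phi$ and the quadratic form $H$ both change by factors $1+O(1/N)$, uniformly in $z$. By Lemma \ref{lem:stein}(iii), the density of $u$ changes by a bounded factor, and so does $\beta$. Hence $h_i$ changes by a bounded factor.

Comparing $h_i$ on a horizontal line with $h_i$ on a strip of width $\varepsilon$, we deduce from \eqref{eq:plane} that
\[
 \int_\R h_i(x+\ii\imag\lambda)\,dx\le\frac C\varepsilon\int_\C h_i(\zeta)\,d\zeta\le CN^ds^{-3/2}.
\]
The real part of $\zeta$ has density at most $N^{k/2}K_N$. Therefore $\E h_i\le CN^{d+k/2}K_Ns^{-3/2}$. Summing over $i$ in \eqref{eq:mh} and using $\E m\le(\E m^2)^{1/2}$ completes the proof.\qed

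\end{document}
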